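# The quantum Gelfand–Kirillov conjecture holds only in type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex simple Lie algebra and let $q\in\mathbb C^\times$ not be a root of unity. We prove that the skew field of fractions of $U_q(\mathfrak g)$ is a quantum Weyl field if and only if $\mathfrak g$ has type $A$. The negative statement holds over every field of characteristic zero. We also prove that, outside type $A$, the dual Poisson–Lie group and the Drinfeld double have no log-canonical coordinates. This disproves the Gekhtman–Shapiro–Vainshtein conjecture for duals and doubles in all these types.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with root lattice $Q$ and weight lattice $P$, and fix a lattice $Q\subseteq M\subseteq P$. Let $k$ be a field of characteristic zero and let $q\in k^\times$ not be a root of unity. Write $U_M$ for the quantized enveloping algebra over $k$ with generators $E_i,F_i,K_\mu$ $(\mu\in M)$.

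The equitable presentation of $U_q(\mathfrak{sl}_2)$ consists of the $q$-Weyl relation $qXY-q^{-1}YX=q-q^{-1}$ and its cyclic shifts in $X,Y,Z$, with $X$ invertible. The elements $X$ and $Y-X^{-1}$ commute up to a factor $q^2$, and together with the Casimir element they generate the skew field of fractions. Terwilliger's equitable presentation of $U_Q$ in higher rank [Te] retains relations of Serre type. One may ask whether $q$-Weyl relations suffice once fractions are allowed.

A *quantum Weyl field* is the skew field of fractions of an algebra
$$k\langle x_1,\dots,x_n\mid x_ix_j=q^{s_{ij}}x_jx_i\rangle,$$
where $(s_{ij})$ is a skew-symmetric integer matrix, possibly degenerate. Equivalently, it is the fraction field of a tensor product of a polynomial ring and $q^s$-Weyl algebras with $s\neq0$. The *quantum Gelfand–Kirillov conjecture* asserts that $\operatorname{Frac}U_M$ is a quantum Weyl field; see [BG, II.10.4] and [FH].

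**Previous results.** The conjecture was proved for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ by Alev and Dumas [AD], for $\mathfrak{sl}_n$ by Fauquant-Millet [FM], and for $\mathfrak{gl}_n$ by Futorny and Hartwig [FH]. Its analogues hold for $U_q(\mathfrak n)$ and $\mathbb C_q[G]$ [AD, IM, Jo, Ca]. In general type, cluster theory realizes $U_q(\mathfrak g)$ through Weyl group invariants in a quantum cluster algebra [Sh]. I know of no earlier result deciding the conjecture for any $\mathfrak g$ outside type $A$.

For ordinary enveloping algebras, Premet [Pr] disproved the Gelfand–Kirillov conjecture outside types $A_n$, $C_n$ and $G_2$. He used the theorem of [CKPR] that the generic adjoint orbit is then not rational over the invariants. In type $C_n$ the generic orbit and the generic conjugacy class *are* rational over the invariants [CKPR], so that obstruction cannot give a complete answer.

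**Theorem A.** *If $\mathfrak g$ is not of type $A$, then $\operatorname{Frac}U_M$ is not $k$-isomorphic to a quantum Weyl field, for any $k,q,M$ as above. For $k=\mathbb C$, the skew field $\operatorname{Frac}U_M$ is a quantum Weyl field if and only if $\mathfrak g$ has type $A$.*

The new part is the negative statement. The positive statement is deduced from [FH] in Section 8.

Let $G$ be the simply connected group of $\mathfrak g$ with its standard Poisson–Lie structure. Let $G^*$ be its dual and $D(G)=G\times G$ its Drinfeld double. Let $G^\dagger$ be $G$ with the bracket pushed forward from $G^*$. Nonzero functions $x_i$ are *log-canonical* if $\{x_i,x_j\}\in\mathbb C\,x_ix_j$ for all $i,j$.

**Theorem B.** *If $G$ is not of type $A$, then none of the Poisson fields $\mathbb C(G^*)$, $\mathbb C(G^\dagger)$, $\mathbb C(D(G))$ is generated by log-canonical functions. In particular, none of these varieties has a compatible generalized cluster structure.*

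The Gekhtman–Shapiro–Vainshtein conjecture, as stated in [GV, §1.1], predicts such structures on $G^\dagger$ and $D(G)$ for every $G$. They exist for $SL_n$ [GSV]. Theorem B does not concern the original part of that conjecture, about Poisson–Lie brackets on $G$ itself. It also gives a negative answer, for these varieties, to the quadratic Poisson Gelfand–Kirillov problem of [GL].

**Method.** Section 4 transfers the quantum problem to a Poisson problem. Reduction modulo primes was used by Premet. The use of the induced bracket on the centre, followed by a limit over primes, follows Tsuchimoto [Ts] and Belov-Kanel and Kontsevich [BK].

The main point is that log-canonical generators pass to the residue fields of Poisson valuations (Section 3). Valuations have been used to distinguish skew fields and Poisson fields in [AD] and [HTWZ]. Here they force rationality of the leaves in all Bruhat strata (Section 5). Subdiagrams of type $C_2$, $G_2$ and $D_4$ produce strata governed by surfaces that are not stably rational (Sections 6 and 7).

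## 2. Notation and quoted results

Let $B=TN$ and $B_-=TN_-$ be opposite Borel subgroups. Let $r$ be the rank and $W$ the Weyl group, with length function $l$ and longest element $w_0$. Using the simple root homomorphisms $\varphi_i:SL_2\to G$, put
$$\sigma_i(z)=\varphi_i\begin{pmatrix}z&-1\\1&0\end{pmatrix},\qquad \dot s_i=\sigma_i(0).$$
Define $\dot w$ by reduced words. The closures of $BwB$ and $B_-wB$ are normal, because Schubert varieties are normal.

Subgroups act on $G$ by conjugation. Put $L=\mathbb C(T)$ and $I=\mathbb C(G)^G=L^W$.

### The Poisson structure

Fix an invariant form on $\mathfrak g$. For a function $f$ on $G$, define $\mathfrak g$-valued functions by
$$(\nabla f,\eta)=\tfrac{d}{dt}f(e^{t\eta}g)\big|_0,\qquad(\nabla' f,\eta)=\tfrac{d}{dt}f(ge^{t\eta})\big|_0,\qquad \xi_f=\nabla f-\nabla'f.$$
Thus $\nabla f=\operatorname{Ad}_g\nabla'f$. Write $\xi_f=\xi_-+\xi_0+\xi_+$ in the triangular decomposition. Up to a nonzero constant, the bracket of $G^\dagger$ is the Semenov-Tian-Shansky bracket [STS, EL]
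$$\{f,f'\}=(2\xi_-+\xi_0,\nabla f')+(2\xi_++\xi_0,\nabla'f').\tag{1}$$
From now on $\mathbb C(G)$ carries this bracket. The dual group is
$$G^*=\{(t^{-1}n_-^{-1},\,tn)\}\subset B_-\times B,$$
and the Poisson map $G^*\to G^\dagger$ sends this element to $n_-t^2n$.

By (1), each $\overline{B_-wB}$ is a Poisson subvariety, and the elements of $I$ are Casimirs. At a regular point of $T$, the Hamiltonian vector of $f$ vanishes only if $\xi_f=0$. So the generic rank is $\dim G-r$, and every Casimir of $\mathbb C(G^*)$ is algebraic over $I$.

### The quantum group

Let $u_1,\dots,u_d$, with $d=\dim\mathfrak g$, be the rescaled PBW root vectors $(q_\beta-q_\beta^{-1})E_\beta$ and $(q_\beta-q_\beta^{-1})F_\beta$, together with the $K_\mu$ for $\mu$ in a basis of $M$. Let $\mathbf q$ be an indeterminate. We use the following results of De Concini, Kac and Procesi [DK, DKP, DP]; see also [Ga, §3].

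**(Q1)** For some integer $m\geq1$, the PBW monomials in the $u_a$ span a form of the quantum group over $\mathbb Z[1/m][\mathbf q^{\pm1}]$. Here the $K_\mu$ may have negative exponents. The form has a filtration whose associated graded algebra is a localized quantum affine space, with parameters powers of $\mathbf q$. Its specializations to fields are noetherian domains. (The integer $m$ clears the denominators in the finitely many straightening relations.)

**(Q2)** At $\mathbf q=1$ the form is commutative, with bracket $[\,\cdot\,,\cdot\,]/(\mathbf q-1)$. Write
$$\{u_a,u_b\}=\Pi_{ab}(u_1,\dots,u_d).$$
Up to scaling the bracket, the fraction field of its complexification is the Poisson subfield
$$\mathcal F_M=\mathbb C(N_-\times N)(t^\mu:\mu\in M)\ \subseteq\ \mathcal F_P=\mathbb C(G^*).$$

**(Q3)** Let $\zeta$ be a root of unity of large prime order $\ell$. The quantum Frobenius map $u_a\mapsto u_a^\ell$ is central, and it is Poisson up to a scalar. Explicitly, $u_a^\ell$ is central modulo $\mathbf q-\zeta$, and
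$$[u_a^\ell,u_b^\ell]\equiv \ell^2(\mathbf q/\zeta-1)\,\Pi_{ab}(u_1^\ell,\dots,u_d^\ell)\pmod{(\mathbf q-\zeta)^2}.$$
Since $\mathbf q-\zeta$ is monic, these congruences hold over $\mathbb Z[1/m,\zeta][\mathbf q^{\pm1}]$.

*Remark.* Allowing arbitrary parameters $q_{ij}\in k^\times$ in a quantum Weyl field does not change Theorem A. Leading terms for the filtration in (Q1), refined by an ordering of $M$, give a homomorphism from $(\operatorname{Frac}U_M)^\times$ to the group of scalar multiples of monomials in a quantum torus. Hence any scalar that is a multiplicative commutator is a power of $q$, as in [AD].

## 3. Toric Poisson fields

In this section Poisson fields contain $\mathbb C$ and brackets are $\mathbb C$-bilinear. The field of Casimirs $Z(F)$ is algebraically closed in $F$. A bracket extends uniquely to any finite extension. We call a finite extension *central* if it is generated by Casimirs.

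Call $F$ **toric** if it is generated over $Z(F)$ by finitely many log-canonical elements.

A **Poisson valuation** is a valuation $v:F^\times\to\mathbb Z$, trivial on $\mathbb C$ and not necessarily surjective, such that
$$v(\{f,g\})\ge v(f)+v(g).$$
Its residue field is a Poisson field. Note that $\{f,g\}/fg$ turns products into sums in each variable. It follows that the order of vanishing along a Poisson prime divisor in a normal Poisson variety is a Poisson valuation.

**Lemma 3.1.** *Let $F$ be toric.*

1. *$F$ is purely transcendental over $Z(F)$.*
2. *The residue field of every Poisson valuation of $F$ is toric.*

*Proof.* Let $x_1,\dots,x_n$ be log-canonical generators. Let $\mathcal M$ be the group generated by $Z(F)^\times$ and the $x_i$, and call its elements monomials.

Each monomial is a joint eigenvector of the $Z(F)$-linear operators $\delta_i=x_i^{-1}\{x_i,\cdot\}$. The eigenvalues define a homomorphism $\mathcal M\to\mathbb C^n$ with kernel $Z(F)^\times$. So $\mathcal M/Z(F)^\times$ is free abelian of finite rank. Lift a basis to $y_1,\dots,y_s$. Distinct Laurent monomials $y^a$ have distinct joint eigenvalues, and so are linearly independent over $Z(F)$. This proves (1).

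Let $v$ be a Poisson valuation, and let $f=\sum c_ay^a$ with $c_a\in Z(F)$. Each term $c_ay^a$ is obtained from $f$ by applying a polynomial in the $\delta_i$ with complex coefficients. The $\delta_i$ do not decrease $v$. Therefore
$$v(f)=\min_a v(c_ay^a).\tag{2}$$
An element of value zero is a quotient of two such sums of equal value. After dividing both by a suitable monomial, we may take that value to be zero.

By (2), the residue field is therefore generated by the residues of the monomials of value zero. These monomials form a group that is finitely generated modulo Casimirs. Their residues are log-canonical, and residues of Casimirs are Casimirs. ∎

Recall that a field extension $\Lambda'/\Lambda$ in characteristic zero is *regular* if $\Lambda$ is algebraically closed in $\Lambda'$. In that case $F\otimes_\Lambda\Lambda'$ is a domain for every field $F\supseteq\Lambda$. Write $F_{\Lambda'}$ for its fraction field.

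Suppose $\mathbb C\subseteq\Lambda\subseteq Z(F)$. Call $F$ **weakly toric over $\Lambda$** if $F_{\Lambda'}$, with the $\Lambda'$-bilinear bracket, is toric for some regular extension $\Lambda'/\Lambda$.

**Lemma 3.2.** *Being weakly toric over $\Lambda$ passes to central extensions, and to residue fields of Poisson valuations trivial on $\Lambda$.*

*Proof.* The first assertion is immediate. For the second, let $\bar F$ be the residue field of $v$. Choose a $\Lambda$-basis $(e_i)$ of $\Lambda'$ and set $v(\sum f_i\otimes e_i)=\min v(f_i)$. Since $\bar F\otimes_\Lambda\Lambda'$ is a domain, this defines a valuation of $F_{\Lambda'}$. It is Poisson and has residue field $\bar F_{\Lambda'}$. Apply Lemma 3.1. ∎

**Lemma 3.3.** *Let $E/F$ be a finite extension of Poisson fields. A discrete valuation of $E$ whose restriction to $F$ is Poisson is itself Poisson.*

*Proof.* Let $\delta\ne0$ be a derivation of $E$ with $v(\delta f)\ge v(f)$ for $f\in F$. We claim that the same inequality holds on $E$.

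The valuation ring of $E$ is a localization of a finite algebra over that of $F$. Hence $c=\min_{g\in E^\times}(v(\delta g)-v(g))$ exists. If $c<0$, then $\delta$ induces a nonzero derivation of degree $c$ on the graded domain $\operatorname{gr}_vE$, and this derivation kills $\operatorname{gr}_vF$. That is impossible for an algebraic extension in characteristic zero.

Apply the claim first to $f^{-1}\{f,\cdot\}$ for $f\in F^\times$, and then to $g^{-1}\{g,\cdot\}$ for $g\in E^\times$. ∎

## 4. From the quantum group to its Poisson field

An isomorphism of skew fields need not specialize at $q=1$, and $q$ may be an algebraic number. We therefore work in finite characteristic.

**Proposition 4.1.** *If $\operatorname{Frac}U_M$ is a quantum Weyl field, then $\mathcal F_M$ is weakly toric over $Z(\mathcal F_M)$.*

*Proof.* Extend scalars so that $k$ is algebraically closed. Put $U=U_M$ and $D=\operatorname{Frac}U$. After a monomial change of variables, $D=\operatorname{Frac}A$, where $A$ is a quantum affine space with central generators $z_1,\dots,z_s$ and further generators $x_1,\dots,x_n$ satisfying
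$$x_ix_j=q^{s_{ij}}x_jx_i,\qquad \det(s_{ij})\ne0.$$

**Step 1: choice of primes.** Write each $u_a$ as a fraction of elements of $A$, and each $x_i$ and $z_j$ as a fraction of elements of $U$. Then write each resulting numerator and denominator as a fraction of elements of the other algebra. Expand all these elements in the monomial basis of $A$ or the PBW basis of $U$. Let $R\subset k$ be the finitely generated ring generated by their nonzero coefficients, by $m$, $q$ and $q-1$, and by the inverses of all of these.

In a finitely generated domain of characteristic zero, the equation $a+b=1$ has only finitely many solutions in units [La]. The powers of $q$ are distinct. So for each $j$ there are arbitrarily large primes $\ell$ such that $1-q^\ell$ lies in a maximal ideal of $R[1/j!]$. The residue field is finite, of characteristic $p>j$. In it $q$ has order exactly $\ell$, so $p\ne\ell$.

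Extend these residue maps to places of $k$. We obtain an infinite set $\mathcal L$ of large primes $\ell\nmid\det(s_{ij})$ and, for each $\ell\in\mathcal L$, a valuation ring $\mathcal O\supseteq R$ of $k$ with residue field $\overline{\mathbb F}_p$. Here $p\to\infty$ as $\ell\to\infty$. In $\mathcal O$ we have
$$q=\zeta(1+\hbar),$$
where $\zeta$ is a primitive $\ell$-th root of unity and $\hbar$ is a nonzero element of the maximal ideal.

**Step 2: reduction of $D$.** Fix $\ell\in\mathcal L$. Taking the minimum value of the coefficients defines valuations $v_U$ on $U$ and $v_A$ on $A$, because the reductions $\bar U$ and $\bar A$ are domains. Both valuations extend to $D$. Their residue skew fields are $\bar D=\operatorname{Frac}\bar U$ and $\operatorname{Frac}\bar A$.

By the choice of $R$, the generators of both algebras, and their chosen numerators and denominators, have value zero for both valuations. We obtain homomorphisms $\bar A\to\bar D$ and $\bar U\to\operatorname{Frac}\bar A$ whose images generate the targets as skew fields.

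Put
$$\phi_a=\bar u_a^{\,\ell},\qquad y_i=\bar x_i^{\,\ell},\qquad \Lambda_\ell=\overline{\mathbb F}_p(\bar z_1,\dots,\bar z_s)\subset\bar D.$$
By (Q1) and (Q3), the $\phi_a$ are central and algebraically independent, and
$$[\bar D:\overline{\mathbb F}_p(\phi_1,\dots,\phi_d)]=\ell^d.\tag{3}$$
Also $\bar D$ is finite over its central subfield $\Lambda_\ell(y_1,\dots,y_n)$. Hence $d\le n+s$. The symmetric argument in $\operatorname{Frac}\bar A$ gives $n+s\le d$.

So the $\bar z_j$ and $y_i$ are algebraically independent. The domain $\bar A$ is finite over the corresponding central polynomial ring, so $\bar A\to\bar D$ is injective. Thus $v_U=v_A$ and $\bar D=\operatorname{Frac}\bar A$. The centre of $\bar D$ is
$$\mathcal Z_\ell=\Lambda_\ell(y_1,\dots,y_n).$$

**Step 3: the bracket.** Let $\mathcal O_D$ be the valuation ring of $D$. Let $\mathcal C\subset\mathcal O_D$ consist of the elements that are central modulo $\hbar\mathcal O_D$. This subring contains $\mathcal O$ and all $z_j$, $x_i^\ell$ and $u_a^\ell$. It is closed under inverting units of $\mathcal O_D$, so its image in $\bar D$ is $\mathcal Z_\ell$.

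For $a\in\mathcal C$, the map $(\ell^2\hbar)^{-1}[a,\cdot]$ is an $\mathcal O$-linear derivation of $\mathcal O_D$. The maximal ideal of $\mathcal O_D$ is generated by that of $\mathcal O$, so this derivation descends to $\bar D$. By antisymmetry, for $a,b\in\mathcal C$ the residue of $(\ell^2\hbar)^{-1}[a,b]$ depends only on $\bar a$ and $\bar b$.

This defines a $\Lambda_\ell$-bilinear biderivation on $\mathcal Z_\ell$. The relations of $A$ and (Q3) give
$$\{y_i,y_j\}=s_{ij}y_iy_j,\qquad\{\phi_a,\phi_b\}=\Pi_{ab}(\phi_1,\dots,\phi_d).\tag{4}$$

**Step 4: a uniform degree bound.** Let $u_a=b_a^{-1}b_a'$ be the fractions chosen in Step 1. Let $c$ bound the total degrees of all $b_a,b_a'$ in the variables $x_i$. It does not depend on $\ell$.

Let $\operatorname{Nm}$ be the determinant of left multiplication on the $\ell^n$-dimensional $\mathcal Z_\ell$-space $\bar D$. Use the basis $\bar x^e$ with $0\le e_i<\ell$. The $(e',e)$ entry of the matrix of $\bar b_a$ has degree at most $c+|e|-|e'|$ in the $\bar x_i$. So $\operatorname{Nm}\bar b_a\in\Lambda_\ell[y]$ has degree at most $c\ell^{n-1}$ in the $y_i$, and likewise for $\bar b_a'$. Now
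$$\phi_a^{\ell^n}=\operatorname{Nm}(\phi_a)=\big(\operatorname{Nm}\bar b_a'/\operatorname{Nm}\bar b_a\big)^\ell.$$
By unique factorization, $\phi_a\in\Lambda_\ell(y)$ has numerator and denominator of degree at most $c$.

**Step 5: return to characteristic zero.** Take ultraproducts along a nonprincipal ultrafilter on $\mathcal L$. The ultraproduct of the fields $\overline{\mathbb F}_p$ is algebraically closed, of characteristic zero and of continuum cardinality. Identify it with $\mathbb C$. Let $\Lambda'$ be the ultraproduct of the $\Lambda_\ell$, and put
$$F'=\Lambda'(y_1,\dots,y_n),\qquad\{y_i,y_j\}=s_{ij}y_iy_j.$$
This is a subfield of the ultraproduct of the $\mathcal Z_\ell$. It is toric, with $Z(F')=\Lambda'$.

By Step 4, the sequences $\phi_a$ define elements of $F'$. They are algebraically independent over $\mathbb C$. By (4), they generate a copy of the Poisson field $\mathcal F_M$. We establish two properties of this embedding.

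*First, $F'=\mathcal F_M\Lambda'$.* For a field $\Omega$ and rational functions $\psi_1,\dots,\psi_d\in\Omega(y)$ of degree at most $c$, consider
$$[\Omega(y):\Omega(\psi)]\in\mathbb N\cup\{\infty\}.$$
This degree is unchanged by extension of $\Omega$. By spreading out and noetherian induction, it is a constructible function on the $\mathbb Z$-scheme of coefficients. In particular it takes only finitely many values. By (3), its value for $\Lambda_\ell$ and $(\phi_a)$ is a power of $\ell$. So this value is $1$ for large $\ell$, and by constructibility it is also $1$ over $\Lambda'$.

*Second, $\mathcal F_M$ is algebraically closed in $F'$.* Suppose $\theta\in F'$ is a root of an irreducible polynomial in $\mathbb C[\phi_1,\dots,\phi_d,X]$ of degree $e\geq1$ in $X$. Irreducibility in bounded degree is a first-order property. So for almost all $\ell$, the component $\theta_\ell$ has degree $e$ over $\overline{\mathbb F}_p(\phi)$. By (3), $e$ divides $\ell^d$ for infinitely many primes $\ell$. Hence $e=1$.

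Put $\Lambda=Z(\mathcal F_M)$. The first property gives $\Lambda\subseteq\Lambda'$, and the second shows that $\Lambda'/\Lambda$ is regular.

Finally, $\mathcal F_M$ and $\Lambda'$ are linearly disjoint over $\Lambda$. Otherwise take a shortest relation $\sum f_ic_i=0$, with $f_i\in\mathcal F_M$, $f_1=1$, and $c_i\in\Lambda'$ independent over $\Lambda$. Bracketing with any element of $\mathcal F_M$ gives a shorter relation, which must be trivial. So all $f_i$ lie in $\Lambda$, a contradiction. Thus $(\mathcal F_M)_{\Lambda'}=F'$ is toric. ∎

## 5. Descent to Bruhat cells

For $w\in W$ put
$$\Psi_w=\mathbb C(BwB)^N,\qquad d_w=\dim\ker(1+w\mid\operatorname{Lie}T).$$
For $\lambda\in P$, define $h^\lambda\in\Psi_w$ by $h^\lambda(n\dot wtn')=t^\lambda$.

**Proposition 5.1.** *Let $F$ be $\mathbb C(G)$ or some $\mathcal F_M$. Suppose that $F$ is weakly toric over $\Lambda=Z(F)$. Then, for every $w\in W$, the field $\Psi_w$ has a Poisson bracket with the following properties.*

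1. *$\Psi_w$ is weakly toric over $\Lambda$.*
2. *The elements of $I$, and the functions $h^\lambda$ with $w\lambda=-\lambda$, are Casimirs.*
3. *The bracket has rank at least $l(w)-d_w$.*

*Proof.* Every subvariety used below dominates $T/W$. So every valuation used is trivial on $I$, and hence on $\Lambda$, whose elements are algebraic over $I$.

**Step 1: descent to $\dot w_0B$.** The extension $\mathcal F_P/\mathcal F_M$ is Galois. Its group consists of central elements $z\in G$ acting by $t\mapsto zt$, and hence by $g\mapsto z^2g$ on $G$. If such an element fixes $I$, then $z^2=1$, so it fixes $\mathbb C(G)$. After replacing $F$ by its central extension $FI$, we may therefore assume that
$$\mathbb C(G)\subseteq F\subseteq\mathcal F_P=\mathbb C(G)(\sqrt{\Delta_1},\dots,\sqrt{\Delta_r}).$$
Here $\Delta_i(n_-tn)=t^{\omega_i}$ are the principal generalized minors.

Choose a saturated Bruhat chain $1=p_0<p_1<\dots<w_0$ with $p_j=s_1\cdots s_j$ for $j\le r$. The varieties $X_j=\overline{B_-p_jB}$ form a chain of normal Poisson varieties from $G$ to $\dot w_0B$. Each is a divisor in the preceding one.

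Put $F^{(0)}=\mathcal F_P$. Inductively, extend $\operatorname{ord}_{X_j}$ from $\mathbb C(X_{j-1})$ to $F^{(j-1)}$, and let $F^{(j)}$ be the residue field. These valuations are Poisson by Lemma 3.3.

Let $1\le j\le r$. For $i>j$, the function $\Delta_i$ is nonzero on $X_j$, since $p_j$ fixes $\omega_i$. The curve $z\mapsto\dot p_{j-1}\sigma_j(z)$ lies in $X_{j-1}$ and passes through $\dot p_j$ at $z=0$. On this curve $\Delta_j=z$. By normality and homogeneity, $X_{j-1}$ is smooth at $\dot p_j$. Hence $\operatorname{ord}_{X_j}\Delta_j=1$.

So each of the first $r$ steps has ramification index at least two. More precisely, induction shows that $F^{(j)}$ contains $\sqrt{\Delta_i}$ for $i>j$ and has degree at most $2^{r-j}$ over $\mathbb C(X_j)$. Thus $F^{(j)}=\mathbb C(X_j)$ for $j\ge r$.

The successive residue fields of $F$ lie between $\mathbb C(X_j)$ and $F^{(j)}$. By Lemma 3.2, $\mathbb C(\dot w_0B)$ is weakly toric over $\Lambda$.

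**Step 2: passage to invariants.** If $f$ and $f'$ are $N$-invariant, then $\xi_f,\xi_{f'}\in\mathfrak n^\perp=\mathfrak b$. Formula (1) becomes
$$\{f,f'\}=(\xi_f,\nabla f'+\nabla'f').\tag{5}$$
The right side is again $N$-invariant. So $\Phi=\mathbb C(G)^N$ is a Poisson subfield.

Conjugation gives an isomorphism $N\times\dot w_0B\to Bw_0B$. Restriction to the Poisson subvariety $\dot w_0B$ is therefore a Poisson isomorphism $\Phi\cong\mathbb C(\dot w_0B)$. Hence $\Phi$ is weakly toric over $\Lambda$.

By (5), the bracket $\{f,f'\}$ is the derivative of $f'$ along $\xi_fg+g\xi_f$. This vector is tangent to $BgB$, so we can now descend through the cells $BwB$.

**Step 3: descent to $BwB$.** Choose a chain
$$G=Y_0\supset Y_1\supset\dots\supset Y_e=\overline{BwB}$$
of closures of $B\times B$-orbits, each a divisor in the preceding one. All of them contain $T$.

To control the quotient by $N$, we use the étale Galois cover of the regular semisimple locus
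$$\widetilde G=G/T\times T^{\rm reg}\longrightarrow G^{\rm rs},\qquad(gT,t)\mapsto gtg^{-1}.$$
Its function field is $\mathbb C(G)\otimes_IL$, so $\mathbb C(\widetilde G)^N=\Phi L$. The bracket and formula (5) lift to $\widetilde G$.

Starting from $Y_e$, choose nested irreducible components $\widetilde Y_j$ of the preimages of the $Y_j$. They are normal and $N$-stable, and they dominate $T^{\rm reg}$.

The open sets $(BN_-\dot u/T)\times T^{\rm reg}$, for $u\in W$, cover $\widetilde G$. Each is $N$-equivariantly isomorphic to $N\times V$, where $V=N_-\times T^{\rm reg}$. Choose one that meets $\widetilde Y_e$. It meets $\widetilde Y_j$ in $N\times V_j$, where
$$V=V_0\supset\dots\supset V_e$$
is a chain of normal varieties, each a divisor in the preceding one. By Step 2, $V$ is a Poisson variety and every $V_j$ is a Poisson subvariety.

Put $\Phi_0=\Phi$. Let $\Phi_{j+1}$ be the residue field of $\Phi_j\subseteq\mathbb C(V_j)$ for $\operatorname{ord}_{V_{j+1}}$. All $\Phi_j$ are weakly toric over $\Lambda$. We claim that
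$$\Phi_j\subseteq\mathbb C(Y_j)^N\subseteq\mathbb C(V_j)=\Phi_jL.\tag{6}$$
The inclusions follow by induction. Indeed $\mathbb C(V_j)=\mathbb C(\widetilde Y_j)^N$, and $\operatorname{ord}_{\widetilde Y_{j+1}}$ restricts to both $\operatorname{ord}_{Y_{j+1}}$ and $\operatorname{ord}_{V_{j+1}}$.

For the equality, let $\mathcal O\supseteq I$ be the valuation ring in $\Phi_j$. The algebra $\mathcal O\otimes_IL$ is finite étale over $\mathcal O$, hence normal. Its image $\mathcal OL$ is thus the integral closure of $\mathcal O$ in $\Phi_jL$. So the residue field of $\Phi_jL$ is $\Phi_{j+1}L$, which completes the induction.

Since $L/I$ is Galois, every field between $\Phi_e$ and $\Phi_eL$ is generated over $\Phi_e$ by elements of $L$. These are Casimirs. By (6), $\Psi_w$ is a central extension of $\Phi_e$. This proves assertion 1.

For $\xi\in\mathfrak b$, the derivative of $h^\lambda$ along $\xi g+g\xi$ is $(w\lambda+\lambda)(\xi_0)\,h^\lambda$. This proves assertion 2.

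**Step 4: the rank.** Take a general point of $V_e$, represented by $g\in BwB$. The ranks of $V_e$ and $V$ agree there. The cotangent space of $V$ is
$$\{a\in\mathfrak g:\ \xi=\operatorname{Ad}_ga-a\in\mathfrak b\},$$
of dimension $\dim N+r$.

By (5), $a$ lies in the kernel of the bivector exactly when $\xi g+g\xi=\nu g-g\nu$ for some $\nu\in\mathfrak n$. Put $\eta=\xi+\nu$. Then $\operatorname{Ad}_g\eta=\nu-\xi$, and therefore
$$\eta\in\mathfrak b\cap\operatorname{Ad}_g^{-1}\mathfrak b,\qquad w\eta_0=-\eta_0,\qquad 2\xi=\eta-\operatorname{Ad}_g\eta.$$
The first two conditions define a space of dimension $\dim N-l(w)+d_w$. The third recovers $\xi$ from $\eta$. Since $g$ is regular, $a\mapsto\xi$ has kernel of dimension $r$.

The kernel of the bivector thus has dimension at most $r+\dim N-l(w)+d_w$. This proves assertion 3. ∎

## 6. Three surfaces

Let $H$ be simply connected of type $C_2$, $G_2$ or $D_4$, with maximal torus $T_H$. In the first two types, let node $1$ be short. In type $D_4$, let $0$ be the central node and $1,2,3$ the other nodes. Put
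$$w=s_1s_2s_1s_2\quad(C_2,\ G_2),\qquad w=s_1s_0s_2s_0s_3s_0\quad(D_4).$$
In type $C_2$ we have $w=-1$. In type $G_2$, $w$ is a rotation of order three, and its conjugates are $w^{\pm1}$. In type $D_4$, $w$ is the signed permutation $\epsilon_1\mapsto\epsilon_2\mapsto-\epsilon_1$, $\epsilon_3\mapsto\epsilon_4\mapsto-\epsilon_3$. Its square $-1$ has length $12$.

In each case $w$ is thus elliptic, meaning that it fixes no nonzero vector, and it has minimal length in its conjugacy class. Using the displayed reduced word, put
$$S=\{\sigma_{i_1}(z_1)\cdots\sigma_{i_{l(w)}}(z_{l(w)})\}\cong\mathbb A^{l(w)}.$$
The finite group $\Gamma=T_H^w$, of order $\det(1-w)$, acts on $S$ by conjugation. Put
$$\kappa=\mathbb C(H)^H,\qquad \Sigma=\begin{cases}\mathbb C(S)&\text{in type }C_2,\\ \mathbb C(S)^\Gamma&\text{in types }G_2,\ D_4.\end{cases}$$

**Proposition 6.1.** *Restriction embeds $\kappa$ in $\Sigma$, and $\Sigma/\kappa$ is regular of transcendence degree two. For every regular extension $\kappa'/\kappa$, the field $\Sigma_{\kappa'}$ is not stably rational over $\kappa'$.*

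We use the classical Brauer obstruction for conic bundles. See [CS] for residues and for the stable birational invariance of the unramified Brauer group.

**Lemma 6.2.** *Let $\Omega$ be a field of characteristic zero. Let $E$ be the function field of a smooth conic over $\Omega(x)$, with quaternion class $\alpha$. Suppose that $\alpha$ has nontrivial residues at three distinct points $x_1,x_2,x_3\in\Omega$, and that the first two residues are equal. Then $E$ is not stably rational over $\Omega$.*

*Proof.* Let $a\in\Omega^\times$ represent the common residue. The class
$$\beta=\Big(a,\frac{x-x_1}{x-x_2}\Big)$$
ramifies exactly at $x_1$ and $x_2$, with residue $a$. At every closed point of $\mathbb P^1$, one of $\beta$ and $\beta-\alpha$ is unramified. These classes have the same image in $\operatorname{Br}E$, so that image is unramified over $\Omega$.

The kernel of $\operatorname{Br}\Omega(x)\to\operatorname{Br}E$ is $\{0,\alpha\}$. If $\beta_E$ came from $\operatorname{Br}\Omega$, then $\beta$ or $\beta-\alpha$ would be constant. But the first ramifies at $x_1$ and the second at $x_3$. ∎

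*Proof of Proposition 6.1.* We exhibit $\Sigma$ as the function field of a smooth conic over a rational function field in one variable over $\kappa$. We then verify the hypotheses of Lemma 6.2 over a finite extension $\kappa_1/\kappa$. This suffices: $\kappa'\otimes_\kappa\kappa_1$ is regular over $\kappa_1$, so the residues remain nontrivial in it.

All elements of $\mathbb C^\times$ are squares. So a conic whose Gram matrix has leading principal minors $2,D_2,D_3$ has class $(D_2,D_3)$.

We compute in weight bases $[1],[2],\dots$. Saying that $\sigma_i(z)$ *acts on the pair* $(a,b)$ means that $[a]\mapsto z[a]+[b]$ and $[b]\mapsto-[a]$. Basis vectors not mentioned are fixed. Write $\tau_1=\operatorname{tr}g$ and $\tau_2=\operatorname{tr}\bigwedge^2g$.

**Type $C_2$.** In the four-dimensional representation, $\sigma_1$ acts on $(1,2)$ and $(3,4)$, and $\sigma_2$ acts on $(2,3)$. Hence
$$\sigma_1(u)\sigma_2(y)\sigma_1(v)\sigma_2(z)=
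\begin{pmatrix}uv-y&v-uz&u&-1\\v&-z&1&0\\u&-1&0&0\\1&0&0&0\end{pmatrix}.$$
The generators of $\kappa$ restrict to
$$\tau_1=uv-y-z,\qquad\tau_2=yz-u^2-v^2+2.$$
Eliminating $y$ gives the surface
$$u^2+v^2-zuv+f(z)=0,\qquad f(z)=z^2+\tau_1z+\tau_2-2.$$
As a conic over $\kappa(z)$ it has class $(z^2-4,f)$.

The roots $\mu_1,\mu_2$ of $f$ are algebraically independent. Take
$$\kappa_1=\mathbb C(\mu_1,\mu_2)\Big(\sqrt{(\mu_1^2-4)(\mu_2^2-4)}\Big).$$
The residues at $\mu_1,\mu_2,2$ are $\mu_1^2-4$, $\mu_2^2-4$ and $(\mu_1-2)(\mu_2-2)$. None is a square in $\kappa_1$, and the first two agree modulo squares.

**Type $G_2$.** In the seven-dimensional representation, $\sigma_2$ acts on $(2,3)$ and $(5,6)$. The element $\sigma_1(u)$ acts on $(1,2)$ and $(6,7)$, and by the symmetric square on the middle three vectors:
$$[3]\mapsto u^2[3]+2u[4]+[5],\qquad[4]\mapsto-u[3]-[4],\qquad[5]\mapsto[3].$$
These normalizations can be made simultaneously because the weight diagram is a path. We get
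$$\sigma_1(u)\sigma_2(y)\sigma_1(v)\sigma_2(z)=
\begin{pmatrix}
uv-y&v^2-uz&u&-v&z&-1&0\\
v&-z&1&0&0&0&0\\
u^2&y-2uv&0&u&-v&0&1\\
2u&-2v&0&1&0&0&0\\
1&0&0&0&0&0&0\\
0&u&0&0&-1&0&0\\
0&1&0&0&0&0&0
\end{pmatrix}.$$
The generators of $\kappa$ restrict to
$$\tau_1=uv-y-z+1,\qquad\tau_2=yz-u^3-v^3+5uv-2y-2z.$$
Put $a=1-\tau_1$, $b=\tau_2+2a-a^2/4$, $c=-a/2-3$ and $z'=a/2-z$. Then $\kappa=\mathbb C(b,c)$, and eliminating $y$ gives
$$u^3+v^3+uvz'+z'^2+c\,uv+b=0.$$

The group $\Gamma$ has order three. A generator has $\alpha_1=\omega$ and $\alpha_2=1$, where $\omega$ is a primitive cube root of unity. The coordinates $u,y,v,z$ belong to the roots $\alpha_1$, $3\alpha_1+\alpha_2$, $2\alpha_1+\alpha_2$, $3\alpha_1+2\alpha_2$. So the generator sends $(u,v)$ to $(\omega u,\omega^2v)$ and fixes $y$ and $z$.

The invariants $p=uv$ and $x=u^2/v$ generate $\mathbb C(u,v)^\Gamma$. Thus $\Sigma$ is the function field of the conic
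$$p^2+xpz'+xz'^2+x(x+c)p+bx=0$$
over $\kappa(x)$. Its class is
$$\big(x(x-4),f\big),\qquad f=x(x+c)^2+b(x-4).$$

Let $\kappa_1$ be the splitting field of $f$. The residue at $0$ is $-4b$. At a root $\mu$ of $f$ the residue is $\mu(\mu-4)=-\mu^2(\mu+c)^2/b$. All four residues are therefore the class of $b$.

It remains to check that $b$ is not a square in $\kappa_1$. The cubic $f$ is irreducible, being linear in $b$ with coprime coefficients. Its discriminant is $-4b\delta$, where
$$\delta=(b+c^2)^2+4c^3+36bc+108b.$$
So the only possible quadratic subextension of $\kappa_1/\kappa$ is $\kappa(\sqrt{b\delta})$. The lowest-degree term of $\delta$ is $108b$, so $\delta$ is not a square in $\kappa$. Hence $\sqrt b\notin\kappa_1$.

**Type $D_4$.** Here $\Gamma$ has order four. It is thus the centre of $H$, and it acts trivially. In the eight-dimensional representation attached to node $1$, the pairs are
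$$\sigma_1:(1,2),(7,8);\quad\sigma_0:(2,3),(6,7);\quad\sigma_2:(3,4),(5,6);\quad\sigma_3:(3,5),(4,6).$$
The matrix of $\sigma_1(a)\sigma_0(z)\sigma_2(b)\sigma_0(x)\sigma_3(c)\sigma_0(y)$ is
$$\begin{pmatrix}
a&by+cz-xyz&xz-b&-c&-z&y&-1&0\\
1&0&0&0&0&0&0&0\\
0&xy-c&-x&0&1&0&0&0\\
0&y&-1&0&0&0&0&0\\
0&b&0&-x&0&1&0&0\\
0&z&0&-1&0&0&0&0\\
0&a&0&0&0&0&0&-1\\
0&1&0&0&0&0&0&0
\end{pmatrix}.$$
Its trace is $\chi_1=a-x$. The adjoint character is $\tau_2=xyz-ax-by-cz$. By triality and cyclic invariance of the trace, the other two fundamental characters are $\chi_2=b-y$ and $\chi_3=c-z$.

So $\Sigma$ is the function field, over $\kappa=\mathbb C(\chi_1,\chi_2,\chi_3,\tau_2)$, of the Fricke cubic
$$x^2+y^2+z^2-xyz+\chi_1x+\chi_2y+\chi_3z+\tau_2=0.$$
As a conic over $\kappa(x)$ it has class $(x^2-4,f)$, where
$$f=(x^2-4)(x^2+\chi_1x+\tau_2)+\chi_2^2+\chi_3^2+\chi_2\chi_3x.$$

Let $\mu_1,\dots,\mu_4$ be the roots of $f$. Since $f(\pm2)=(\chi_2\pm\chi_3)^2$, the field $\kappa(\mu_1,\dots,\mu_4)$ is obtained from $\mathbb C(\mu_1,\dots,\mu_4)$ by adjoining square roots of $\prod(\mu_i-2)$ and $\prod(\mu_i+2)$. In particular the $\mu_i$ are algebraically independent. Form $\kappa_1$ by also adjoining a square root of $(\mu_1^2-4)(\mu_2^2-4)$.

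The residue at $\mu_i$ is $\mu_i^2-4$, and the first two residues agree. In any product of the three radicands, the exponents of $\mu_1-2$ and $\mu_2-2$ are equal. So are those of $\mu_3-2$ and $\mu_4-2$. Hence no $\mu_i^2-4$ is a square in $\kappa_1$. ∎

## 7. Proof of the negative results

**Theorem 7.1.** *If $G$ is not of type $A$, then neither $\mathbb C(G)$ nor any $\mathcal F_M$ is weakly toric over its field of Casimirs.*

*Proof.* Suppose that one of these fields is weakly toric over its Casimir field $\Lambda$.

The Dynkin diagram contains a subdiagram $J$ of type $C_2$, $G_2$ or $D_4$. Let $G_J$ be the corresponding Levi subgroup, $Z_J$ its connected centre, and $H$ its derived group. The group $H$ is simply connected. Use the notation of Section 6 for $H$, and put $B_J=B\cap G_J$ and $N_J=N\cap G_J$. By Proposition 5.1, $\Psi_w$ is weakly toric over $\Lambda$.

**Identification of $\Psi_w$.** Let $N^J$ be the unipotent radical of the standard parabolic with Levi factor $G_J$. Then $BwB=(B_JwB_J)N^J$.

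For general $y\in B_JwB_J$, the operator $1-\operatorname{Ad}y$ is invertible on $\operatorname{Lie}N^J$. Indeed, this open condition holds somewhere on $T$, which lies in the closure of the cell. For such $y$, the coset $yN^J$ is a single $N^J$-conjugacy class. Hence $\Psi_w=\mathbb C(B_JwB_J)^{N_J}$.

He and Lusztig [HL, Theorem 3.6(ii)] proved that, for $w$ elliptic and of minimal length in its class, conjugation gives a bijection $N_J\times S\to N_J\dot wN_J$. Since $w$ is elliptic, every element of $\dot wT$ is $T_H$-conjugate to an element of $\dot wZ_J$. So $N_J\times ST\to B_JwB_J$ is also bijective, and
$$\Psi_w=\mathbb C(ST).$$

The map $(s,t,z)\mapsto tst^{-1}z$ makes $\widetilde E=\mathbb C(S\times T_H\times Z_J)$ a finite extension of $\Psi_w$. Its subfield $\kappa(Z_J)$ contains $I$ and has transcendence degree $r$. It is therefore algebraic over $I$, and it consists of Casimirs.

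**Types $G_2$ and $D_4$.** Let $\gamma\in\Gamma$ act by $(s,t,z)\mapsto(\gamma s\gamma^{-1},t\gamma^{-1},z)$. Put
$$E=\widetilde E^{\,\Gamma}=\mathbb C(ST_H\times Z_J)=\Psi_w\cdot\mathbb C(Z_J),\qquad C=\kappa(Z_J).$$
Then $E$ is a central extension of $\Psi_w$. The generic fibre of $(S\times T_H)/\Gamma\to S/\Gamma$ is a torsor under a split torus. By Hilbert's Theorem 90, $E$ is purely transcendental over $\Sigma_C$. Also $d_w=0$ and $\operatorname{trdeg}_CE=l(w)$.

**Type $C_2$.** For a root $\lambda$ of $H$ we have $w\lambda=-\lambda$. The Casimir $h^\lambda$ pulls back to $t^{-2\lambda}$. So $\mathbb C(T_H)\subset\widetilde E$ also consists of Casimirs. Put
$$E=\widetilde E=\Psi_w\cdot\mathbb C(T_H\times Z_J),\qquad C=\kappa(T_H\times Z_J).$$
Again $E$ is a central extension of $\Psi_w$. We have $E=\Sigma_C$ and $\operatorname{trdeg}_CE=2=l(w)-d_w$.

**Conclusion.** In every case, $C$ consists of Casimirs and is purely transcendental over $\kappa$. The field $E$ is purely transcendental over $\Sigma_C$, hence regular over $C$. By the rank bound in Proposition 5.1, the Hamiltonian derivations span $\operatorname{Der}_C(E)$. Thus $Z(E)=C$, and in particular $\Lambda\subseteq C$.

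By Lemma 3.2, $E_{\Lambda'}$ is toric for some regular extension $\Lambda'/\Lambda$. Put $\kappa'=C_{\Lambda'}$, which is regular over $\kappa$. The extension $E_{\Lambda'}/\kappa'$ is regular, and the Hamiltonian derivations still span its derivations. So $Z(E_{\Lambda'})=\kappa'$.

By Lemma 3.1, $E_{\Lambda'}$ is purely transcendental over $\kappa'$. It is also purely transcendental over $\Sigma_{\kappa'}$. Hence $\Sigma_{\kappa'}$ is stably rational over $\kappa'$, contradicting Proposition 6.1. ∎

*Proof of the negative part of Theorem A.* Combine Proposition 4.1 and Theorem 7.1. ∎

*Proof of Theorem B.* The cases $G^*$ and $G^\dagger$ follow from Theorem 7.1. For $D(G)$, by Lemma 3.1, it suffices to join $D(G)$ to $G^*$ by a chain of normal Poisson subvarieties, each a divisor in the preceding one.

Identify $\mathfrak d=\operatorname{Lie}D(G)$ with its dual by the form of the Manin triple. The dual Lie algebra is then the direct sum of the diagonal $\mathfrak g$ and $\mathfrak g^*$, with the bracket of one summand reversed. If $\mathfrak a\supseteq\mathfrak g^*$ is a subalgebra of $\mathfrak d$, then $\mathfrak a^\perp$ is an ideal of $\mathfrak g^*$, and hence of $\mathfrak d^*$. So every closed connected subgroup containing $G^*$ is a Poisson subgroup.

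This applies to the subgroups $P_i^-\times B$ and $B_-\times P_i$, where $P_i$ and $P_i^-$ are the minimal parabolics. Since multiplication is Poisson, their products $\overline{B_-uB_-}\times\overline{BvB}$ are Poisson subvarieties. They give a chain from $D(G)$ to $B_-\times B$. The preimages of a flag of subtori in $(B_-\times B)/G^*\cong T$ complete the chain.

Finally, an extended cluster of a compatible generalized cluster structure is by definition a log-canonical generating set of the function field. ∎

## 8. Type A

Let $k=\mathbb C$ and $\mathfrak g=\mathfrak{sl}_n$. Grade $U_q(\mathfrak{gl}_n)$ by giving its Cartan generators $K_1,\dots,K_n$ degree one and its root generators degree zero.

By the Harish-Chandra isomorphism, its centre is $\mathbb C[z_1,\dots,z_{n-1},\delta^{\pm1}]$, with algebraically independent homogeneous generators and $\delta=K_1\cdots K_n$. Futorny and Hartwig [FH, Theorem I and its proof] identify $\operatorname{Frac}U_q(\mathfrak{gl}_n)$ with the fraction field of a tensor product of quantum planes over $\mathbb C(z_1,\dots,z_{n-1},\delta)$. The parameters are $q$ and $q^2$. Call the generators of these planes $x_i$.

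Let $e=[M:Q]$, a divisor of $n$, and adjoin a central element $\delta^{1/e}$. The resulting algebra has degree-zero part $U_M$, and it is a skew Laurent extension of $U_M$ by $K_1$. The lowest degree defines a valuation $v$ on its fraction field, with residue skew field $\operatorname{Frac}U_M$.

Consider a Laurent polynomial in the $x_i$, the $z_j$ and $\delta^{1/e}$. Conjugation by the $x_i$ preserves $v$, and distinct monomials in the $x_i$ have distinct joint eigenvalues. The central generators are homogeneous and algebraically independent. As in (2), it follows that the value of the polynomial is the minimum of the values of its terms.

So the monomials of value zero have linearly independent residues, and these residues generate $\operatorname{Frac}U_M$. They span a quantum torus whose parameters are powers of $q$. Hence $\operatorname{Frac}U_M$ is a quantum Weyl field. This completes the proof of Theorem A. ∎
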